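\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Os}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}

\title[Cube-root bounds in dependent media]{Cube-root bounds for rotationally invariant first-passage percolation in dependent media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We bound the passage time $T_n$ of rotationally invariant first-passage percolation on $\R^d$, $d\geq2$, on the cube-root scale. If the density has a finite range of dependence, then $|T_n-\mu n|$ is at most of order $n^{1/3+\eps}$ for every $\eps>0$, with tails $\exp(-ct^{3/2})$. No representation of the density by independent variables is needed. For local functions of white noise or of a Poisson process, where Armstrong and Bou-Rabee~\cite{AB} obtained an unspecified exponent below $1/2$, the bound holds with $\eps=0$. The exponent $1/3$ survives Gaussian correlations decaying like $|x|^{-a}$ when $a\geq3/2$. This threshold is optimal: for $a\leq3/2$ we determine the variance exponent in every dimension. The proof combines a coupling of two competing sources with an induction on the exponent.
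\end{abstract}
\maketitle

\section{Introduction}

Let $\rho$ be a random density on $\R^d$, $d\geq2$, with values in a fixed compact subinterval of $(0,\infty)$. Suppose that its law is invariant under rigid motions, that is, under rotations and translations. First-passage percolation studies the random metric
\begin{equation*}
T(x,y)\coloneqq\inf_\pi\int_\pi\rho(z)\,|dz|\,,
\end{equation*}
in which $\pi$ runs through the rectifiable curves joining $x$ to $y$. We call $T(x,y)$ the \emph{passage time}, abbreviate $T(0,ne_1)$ to $T_n$ for real $n>0$, and let $\mu\coloneqq\lim_n\E[T_n]/n$ be the \emph{time constant}. The density has a \emph{finite range of dependence} if its restrictions to two sets are independent whenever the distance between the sets exceeds a fixed constant.

\begin{theorem}\label{thm:main}
Suppose that $\rho$ is continuous and has a finite range of dependence. For each $\eps>0$ there is $C<\infty$ such that
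\begin{equation}\label{eq:main}
\E\biggl[\exp\biggl(\Bigl(\frac{|T(0,x)-\mu|x||}{C|x|^{1/3+\eps}}\Bigr)^{3/2}\biggr)\biggr]\leq2\qquad\text{whenever }|x|\geq1\,.
\end{equation}
If instead $\rho$ is a local function of white noise or of a Poisson process, in the sense of Assumption~\ref{ass:local} below, then~\eqref{eq:main} holds with $\eps=0$.
\end{theorem}

For the densities in the second statement, Armstrong and Bou-Rabee~\cite[Theorems~1.1 and~1.2]{AB} bounded the first exponential moment on the scale $|x|^{1/2-c}$, for an unspecified $c>0$. The first power saving in the variance, in the plane, is due to Basu, Sidoravicius and Sly~\cite{BSS23,BSS}. Also in the plane, an unrefereed draft states that $\Var[T_n]\leq Cn^{2/3}$ for such densities, and a second one proposes a matching lower bound under a nondegeneracy condition~\cite{Drafts}. We know these drafts only through the account of Spece~\cite{Spece}, and we do not use them. For $d=2$, the exponents $1/3$ and $3/2$ in~\eqref{eq:main} are the ones predicted by Kardar--Parisi--Zhang universality.

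These results, like the logarithmic gain of Benjamini, Kalai and Schramm~\cite{BKS} and its extension to some dependent weights~\cite{vdBK}, concern environments built from independent variables. A field with a finite range of dependence need not be a local function of independent variables, even on $\Z$~\cite{AGKV}. Under this hypothesis alone, the best concentration known to us is on the scale $|x|^{1/2}$. It was obtained by Armstrong, Cardaliaguet and Souganidis~\cite{ACS} with the martingale method of Kesten~\cite{Kesten}.

We do not know whether $\eps$ can be removed from the first statement of Theorem~\ref{thm:main}. For $d\geq3$ and a finite range of dependence, the true exponent is expected to be smaller than $1/3$, and we do not prove this. In the larger class treated below, however, the exponent $1/3$ is attained in every dimension.

\subsection{General densities}

We work with two classes of densities. The first is that of~\cite{AB}.

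\begin{assumption}\label{ass:local}
The noise $\omega$ is Gaussian white noise or a homogeneous Poisson process on $\R^d$, and $\rho=\rho(\omega,x)$ is a Borel function with values in a compact subinterval of $(0,\infty)$. It depends on $\omega$ only through the restriction of $\omega$ to the closed unit ball around $x$, and it satisfies $\rho(\omega\circ g^{-1},gx)=\rho(\omega,x)$ for all rigid motions $g$.
\end{assumption}

The \emph{cost} of a curve is the integral of the density along it. A curve from $x$ to $y$ is a \emph{geodesic} if its cost is $T(x,y)$, and a \emph{near-geodesic} if its cost is at most $T(x,y)+1$.

\begin{theorem}\label{thm:local}
Under Assumption~\ref{ass:local}, the bound~\eqref{eq:main} holds with $\eps=0$. Moreover, for $|x|\geq1$ and $h\geq0$, the probability that some near-geodesic from $0$ to $x$ reaches distance $h|x|^{2/3}$ from the segment $[0,x]$ is at most $Ce^{-ch^3}$.
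\end{theorem}

The second class combines an arbitrary field of finite range with a Gaussian field of infinite range.

\begin{assumption}\label{ass:dep}
The density is $\rho=\psi(\eta,\chi*\omega)$, where:
\begin{enumerate}
\item \emph{Finite range part:} $\eta$ is a continuous real random field, invariant in law under rigid motions, whose restrictions to two sets at distance at least one are independent;
\item \emph{Gaussian part:} $\omega$ is white noise independent of $\eta$, and $\chi$ is a radial $C^1$ function with $|\chi(x)|+|\nabla\chi(x)|\leq C(1+|x|)^{-(d+a)/2}$ for some $a>0$;
\item \emph{Boundedness:} $\psi$ is continuous, is uniformly Lipschitz in its second argument, and takes values in a compact subinterval of $(0,\infty)$.
\end{enumerate}
\end{assumption}

We use the continuous version of $\chi*\omega$. If $a<d$ and $\chi$ is comparable to $(1+|x|)^{-(d+a)/2}$, then the covariance of this field decays like $|x|^{-a}$. Let
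\begin{equation*}
\theta_a\coloneqq\max\Bigl\{\frac13,\ \frac{3-a}{3+a},\ 1-\frac a2\Bigr\}\,.
\end{equation*}
The three terms are the largest for $a\geq3/2$, for $1\leq a\leq3/2$ and for $a\leq1$, respectively.

\begin{theorem}\label{thm:general}
Under Assumption~\ref{ass:dep}, the bound~\eqref{eq:main} holds for every $\eps>0$, with $\theta_a$ in place of~$1/3$.
\end{theorem}

The case $\chi=0$ is, after a dilation, the first statement of Theorem~\ref{thm:main}. The next theorem shows that $\theta_a$ cannot be lowered for any $a\leq3/2$ and any $d$. It applies, for example, to $\psi=2+\tanh$ and $\chi(x)=(1+|x|^2)^{-(d+a)/4}$.

\begin{theorem}\label{thm:sharp}
Let $\rho=\psi(\chi*\omega)$ satisfy Assumption~\ref{ass:dep} with $a\leq3/2$. Suppose that $\chi(x)\geq c(1+|x|)^{-(d+a)/2}$ and that $\psi$ is $C^1$ with $\psi'(t)\geq ce^{-C|t|}$. Then
\begin{equation*}
\Var[T_n]=n^{2\theta_a+o(1)}\qquad\text{as }n\to\infty\,.
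\end{equation*}
If also $a>1$, then, with probability tending to one, the maximal distance from every geodesic between $0$ and $ne_1$ to the segment $[0,ne_1]$ is $n^{3/(3+a)+o(1)}$.
\end{theorem}

Integrating the covariance along the direction of travel leaves a transverse correlation $|x|^{1-a}$. With this translation, the exponents for $1<a\leq3/2$ and the threshold $3/2$ agree with the predictions of Medina, Hwa, Kardar and Zhang~\cite{MHKZ} for planar directed models. Lacoin~\cite{Lacoin} proved superdiffusive bounds for directed polymers with slowly decaying correlations, and Dembin, Elboim and Peled~\cite{DEP} found exact exponents for minimal surfaces in fractional Brownian environments. For undirected Gaussian models with rapidly decaying correlations, Dewan~\cite{Dewan} proved a variance bound that is linear up to logarithms.

\subsection{Proof overview}\label{ssec:overview}

We divide $\rho$ by $\mu$, so that $\mu=1$, and fix $\Lambda\geq1$ with $\Lambda^{-1}\leq\rho\leq\Lambda$. Suppose that $|T_n-n|$ is at most of order $n^\theta$. Then near-geodesics of length $n$ stay within distance $n^\xi$ of a segment, where $\xi=(1+\theta)/2$. Hence the passage times along two parallel segments somewhat more than $n^\xi$ apart are nearly independent, and their difference controls the fluctuations of each. If we know that
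\begin{equation*}\tag{a}
|T(0,x)-T(0,y)|\ \text{ is at most of order }\ |x-y|^{1/2}\qquad\text{when }|x|=|y|\,,
\end{equation*}
then we may replace $\theta$ by $\xi/2$, and the fixed point is $\theta=1/3$. In the plane, this reasoning goes back to Huse, Henley and Fisher~\cite{HHF}.

To prove~(a), we bring $x$ to $y$ by about $|x-y|$ small rotations $g$ around the origin. For each of them and every $s\in\R$, we show that
\begin{multline*}\tag{b}
\E\bigl[\min\{T(gx,0),T(y,0)+s\}\bigr]\leq\E\bigl[\min\{T(x,0),T(y,0)+s\}\bigr]\\
+C\,\Pp\bigl[|T(x,0)-T(y,0)-s|\leq C\bigr]\,.
\end{multline*}
The integral over $s$ of the last term is a constant, so each rotation changes the variance of the difference by a bounded amount.

We obtain~(b) from a coupling. In a second environment, a red cluster grows from $x$, and a blue cluster starts from $y$ with a delay $s$. The blue cluster copies the first environment and the red cluster copies its rotation by $g$. Where they meet, blue has priority. A red curve can therefore be replaced by a blue one up to its \emph{last} visit to the neighborhood of the blue cluster. We lose a constant once, however long the curve follows the interface, and only when the two sources are nearly tied.

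A competition between two sources with a delay, in which weights are assigned according to the winner, appears for planar last-passage percolation in the work of Qian~\cite[Appendix~C]{Qian}, who builds on earlier drafts; see also the title of the first draft in~\cite{Drafts}. The idea of deriving diffusive increments from a symmetry of the noise was suggested by the integration by parts of Gu and Quastel~\cite{GQ}.

Under Assumption~\ref{ass:dep}, this coupling is not available on the unit scale, since conditioning on the explored region can create dependence of long range. We apply it instead on a scale slightly smaller than $n$. This improves a given exponent $\theta>\theta_a$ only a little, and we conclude by an induction on the exponent (Section~\ref{sec:induction}).

\emph{Step 1 (Section~\ref{sec:directed}).} We prove~(a) for a directed model with independent layers and bounded disorder. Within a layer, a finite range of dependence is enough.

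\emph{Step 2 (Section~\ref{sec:shells}).} We cut the ball of radius $n$ into $K$ shells of width $\ell=n/K$, with $K$ a small power of $n$. In units of $\ell^\xi$ for distance and $\ell^\theta$ for time, the passage times across the shells are close to such a model. At distance $n^\xi$, Step~1 then bounds the increments in~(a) by about $\ell^\theta K^{\xi/2}=n^\theta K^{\xi/2-\theta}$. This gains a power of $n$ when $\theta>1/3$.

\emph{Step 3 (Section~\ref{sec:completion}).} We complete the induction step by comparing two parallel segments. We then prove Theorem~\ref{thm:sharp} by shifting the noise in a tube, as Wehr and Aizenman~\cite{WA} did for directed polymers.

\emph{Step 4 (Section~\ref{sec:local}).} Under Assumption~\ref{ass:local}, we construct the coupling on the unit scale, and deduce Theorem~\ref{thm:local} with no loss in the exponent.

\subsection{Notation and conventions}

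Following~\cite[Appendix~A]{AKM}, for $\alpha\geq1$ we write $X\leq\Os_\alpha(\sigma)$ when $\E[\exp((X_+/\sigma)^\alpha)]\leq2$, and $X\leq Y+\Os_\alpha(\sigma)$ when $X-Y\leq\Os_\alpha(\sigma)$. Up to a constant factor in $\sigma$, this is equivalent to the tail bound $\Pp[X>\sigma t]\leq Ce^{-ct^\alpha}$ for $t\geq0$. The least $\sigma$ with $|X|\leq\Os_\alpha(\sigma)$ is a norm of $X$, and conditional expectations do not increase it. A maximum of $J$ variables, each at most $\Os_\alpha(\sigma)$, is at most $C\sigma\log(2J)+\Os_\alpha(C\sigma)$.

Summing this union bound over scales gives the standard \emph{chaining bound}. Let $X$ be a continuous process on a compact set $Z$, with $|X(z)|\leq\Os_\alpha(\sigma)$ for all $z$. Suppose that for each $j\geq0$ there is a subset of $Z$ with at most $J2^{Cj}$ points which contains, for every $z\in Z$, a point $z'$ with $|X(z)-X(z')|\leq\Os_\alpha(2^{-j}\sigma)$. Then
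\begin{equation}\label{eq:chaining}
\sup_Z|X|\leq C\sigma\log(2J)+\Os_\alpha(C\sigma)\,.
\end{equation}

An event depending on $n$ holds \emph{with overwhelming probability} if its complement has probability $O(n^{-k})$ for every $k$. The letters $c$ and $C$ stand for positive constants that depend on $d$, on the data in the assumptions and on the exponents fixed at the time, but never on $n$. The unit sphere of $\R^d$ is $\Sp$, and $\angle(u,v)$ is the angle between $u$ and $v$. For an open set $V$, we let $T^V$ be the passage time for the density equal to $\rho$ on $V$ and to $\Lambda$ elsewhere. Thus $T^V\geq T$, with equality at $(x,y)$ if all near-geodesics from $x$ to $y$ lie in $V$.

\section{Preliminaries}\label{sec:prelim}

We begin with four elementary facts, valid under either assumption. First, every subarc of a near-geodesic is a near-geodesic. Comparing it with a segment shows that a near-geodesic from $x$ to $y$ has length at most $\Lambda(\Lambda|x-y|+1)$, and has length at most $Cw$ in any ball of radius $w\geq1$. The same is true for $T^V$. Second,
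\begin{equation}\label{eq:detour}
(|z-x|+|z-y|)^2\geq|x-y|^2+4\dist(z,[x,y])^2\,.
\end{equation}
Third, subadditivity gives $\E[T_n]\geq n=\lim_j2^{-j}\E[T_{2^jn}]$. Hence, for $\theta<1$,
\begin{equation}\label{eq:mean}
\E[T_{2n}]\geq2\E[T_n]-Cn^\theta\ \text{ for all }n\geq1\quad\implies\quad0\leq\E[T_n]-n\leq C'n^\theta\ \text{ for all }n\geq1\,.
\end{equation}
Fourth, let $x=ne_1$, and let $b$ be orthogonal to $e_1$ with $|b|\leq n$. With $y\coloneqq b/2+(n^2-|b|^2/4)^{1/2}e_1$,
\begin{equation}\label{eq:three}
T(0,x)-T(b,x+b)=\bigl(T(0,x)-T(0,y)\bigr)+\bigl(T(y,0)-T(y,b)\bigr)+\bigl(T(b,y)-T(b,x+b)\bigr)\,.
\end{equation}
Each difference on the right compares the passage times from the center of a sphere of radius $n$ to two of its points, at distance at most $|b|$ from each other.

The first lemma turns inequalities of the form~(b) into a Gaussian bound.

\begin{lemma}\label{lem:criterion}
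Let $X_0,\ldots,X_k$ be bounded random variables with equal means and $|X_k-X_0|\leq Mk$. Suppose that, for $1\leq j\leq k$ and $s\in\R$,
\begin{equation*}
\E[\min\{X_{j-1},X_0+s\}]\leq\E[\min\{X_j,X_0+s\}]+M\,\Pp[|X_j-X_0-s|\leq M]\,.
\end{equation*}
Then $X_k-X_0\leq\Os_2(CMk^{1/2})$.
\end{lemma}

\begin{proof}
Let $D_j\coloneqq X_j-X_0$. As $\min\{X_j,X_0+s\}=X_j-(D_j-s)_+$, the hypothesis reads
\begin{equation*}
\E[(D_j-s)_+]\leq\E[(D_{j-1}-s)_+]+M\,\Pp[|D_j-s|\leq M]\,.
\end{equation*}
For $0<\lambda\leq1/(4M)$, integration against $\lambda^2e^{\lambda s}\,ds$ gives $\E[e^{\lambda D_j}]\leq\E[e^{\lambda D_{j-1}}]+3M^2\lambda^2\E[e^{\lambda D_j}]$. Therefore $\E[e^{\lambda D_k}]\leq e^{4kM^2\lambda^2}$. For $0<t\leq Mk$, the choice $\lambda=t/(8kM^2)$ gives $\Pp[D_k>t]\leq e^{-t^2/(16kM^2)}$. For larger $t$ this probability is zero.
\end{proof}

From here to the end of Section~\ref{sec:completion}, Assumption~\ref{ass:dep} is in force. Let $\F(U)$ be the $\sigma$-algebra generated by $\eta|_U$ and $\omega|_U$. These $\sigma$-algebras are independent for sets at mutual distances at least one. The next lemma measures the effect on $T^V$ of the white noise outside a set $U$.

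\begin{lemma}\label{lem:gauss}
Let $1\leq H\leq r$, and let $U$ and $V$ be open sets with $\operatorname{diam}V\leq r$. Suppose that the points of $V$ at distance less than $H$ from $U^c$ are covered by two balls of radius $h\geq1$, or that there are no such points and $h=0$. If $X$ is a function of $T^V$ that is $1$-Lipschitz for the uniform norm, then
\begin{equation*}
\bigl|X-\E[X\mid\eta,\omega|_U]\bigr|\leq\Os_2\bigl(C\log(2r)\,(h+rH^{1-a}+r^{2-a})^{1/2}\bigr)\,.
\end{equation*}
If $V\subseteq U$, then this conditional expectation equals $\E[X\mid\F(U)]$.
\end{lemma}

\begin{proof}
The last assertion holds because $X$ is a function of $\eta|_V$ and $\omega$. For the bound, we condition on $\eta$ and $\omega|_U$ and use Gaussian concentration~\cite[Section~4.5]{Bogachev}: if adding any $f\in L^2(U^c)$ to $\omega$ changes $X$ by at most $\sigma\|f\|_{L^2}$, then $X$ is within $\Os_2(C\sigma)$ of its conditional mean.

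Let $\nu$ be the length measure on the part in $V$ of a near-geodesic for $T^V$. Adding $f$ changes the cost of this curve by at most $C\|f\|_{L^2}\,\||\chi|*\nu\|_{L^2(U^c)}$, so it is enough to bound the last norm. We have $|\chi|*\nu\leq C\sum_wg_w$, where $w$ ranges over $1,2,4,\ldots$ and
\begin{equation*}
g_w(z)\coloneqq w^{-(d+a)/2}\,\nu\{x:|x-z|\leq w\}\,.
\end{equation*}
A ball of radius $w$ has $\nu$-measure at most $C\min\{w,r\}$. Bounding one factor $g_w$ by its supremum and integrating the other, we get
\begin{equation*}
\|g_w\|_{L^2(U^c)}^2\leq Cw^{-a}\min\{w,r\}\,\nu\{x:\dist(x,U^c)\leq w\}\,.
\end{equation*}
This is at most $C\min\{h,r\}w^{1-a}$ for $w<H$, at most $Crw^{1-a}$ for $H\leq w\leq r$, and at most $Cr^2w^{-a}$ for $w>r$. Summing the square roots over $w$ proves the lemma.
\end{proof}

We call $\theta\in(0,1)$ \emph{admissible} if, for every $\eps>0$, we have $|T_n-n|\leq n^{\theta+\eps}$ with overwhelming probability. As in Howard and Newman~\cite{HN}, isotropy shows that the choice of centering is irrelevant.

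\begin{lemma}\label{lem:center}
Let $\theta\in(0,1)$. If there are numbers $m_n$ such that $|T_n-m_n|\leq n^\theta$ with overwhelming probability, then $\theta$ is admissible.
\end{lemma}

\begin{proof}
Since $0\leq T_n\leq\Lambda n$, we have $|\E[T_n]-m_n|\leq Cn^\theta$ for large $n$. A curve from $0$ to $2ne_1$ contains disjoint subarcs that join its two endpoints to the spheres of radius $n$ around them. A union bound over unit nets of these spheres gives $T_{2n}\geq2m_n-Cn^\theta$ with overwhelming probability. So~\eqref{eq:mean} applies, and $|m_n-n|\leq Cn^\theta$ for large $n$.
\end{proof}

The induction can start from any admissible exponent, so a crude bound will do.

\begin{lemma}\label{lem:base}
Every $\theta<1$ larger than $\max\{2/3,1-a/2\}$ is admissible.
\end{lemma}

\begin{proof}
Let $n$ be large and $L\coloneqq\lceil n^{1/3}\rceil$. For integers $0\leq j<L$, let $V_j$ be the set of points with no coordinate in $[j,j+1]+L\Z$. It is a union of cubes at mutual distances at least one. Let $Y_j\coloneqq T^{V_j}(0,ne_1)$. Each point lies outside at most $2d$ of the sets $V_j$, so
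\begin{equation*}
T_n\leq\min_jY_j\leq T_n+1+Cn/L\,.
\end{equation*}
Given $\omega$, the variable $Y_j$ is a function of the independent restrictions of $\eta$ to finitely many cubes. A near-geodesic for $Y_j$ meets at most $Cn/L$ cubes, and changing $\eta$ in one of them raises its cost by at most $CL$. Talagrand's convex distance inequality~\cite[Theorem~4.1.1]{Talagrand} therefore gives
\begin{equation*}
\Pp[Y_j\leq u\mid\omega]\;\Pp\bigl[Y_j\geq u+1+Ct(nL)^{1/2}\bigm|\omega\bigr]\leq e^{-t^2/4}\qquad\text{for }u\in\R,\ t>0\,.
\end{equation*}
Thus each $Y_j$ is within $\Os_2(Cn^{2/3})$ of its conditional median. By the union bound, $T_n$ is within $\Os_2(Cn^{2/3}\log n)$ of a function of $\omega$, and hence of $\E[T_n\mid\omega]$.

Next, $\E[T_n\mid\omega]-\E[T_n]$ is the conditional expectation of $T_n-\E[T_n\mid\eta]$ given $\omega$. Lemma~\ref{lem:gauss}, with $U$ empty, $V$ a ball containing all near-geodesics and $h=H=r=Cn$, bounds it by $\Os_2(C(n+n^{2-a})^{1/2}\log n)$. Lemma~\ref{lem:center} completes the proof.
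\end{proof}

An admissible exponent confines near-geodesics, by the straightness argument of Newman~\cite{Newman}.

\begin{lemma}\label{lem:straight}
Let $\theta$ be admissible, let $\xi\coloneqq(1+\theta)/2$ and let $\eps>0$. With overwhelming probability, for all $|p|,|q|\leq n$ and every point $z$ of every near-geodesic from $p$ to $q$,
\begin{align}
|T(p,q)-|p-q||&\leq n^\eps(1+|p-q|)^\theta\,,\label{eq:uniform}\\
\dist(z,[p,q])&\leq n^\eps\bigl(1+\min\{|z-p|,|z-q|\}\bigr)^\xi\,.\label{eq:straight}
\end{align}
\end{lemma}

\begin{proof}
All these near-geodesics lie in a ball of radius $Cn$. We take a union bound over the pairs of integer points of this ball at distance at least $n^{\eps/2}$. Since $T$ is Lipschitz, this gives~\eqref{eq:uniform} for all pairs in the ball.

For $z$ as in the statement, $T(p,z)+T(z,q)\leq T(p,q)+1$. By~\eqref{eq:uniform} and~\eqref{eq:detour},
\begin{equation}\label{eq:weakstraight}
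\dist(z,[p,q])\leq Cn^{\eps/2}(1+|p-q|)^\xi\,.
\end{equation}
By symmetry, it remains to treat $z$ with $1\leq|z-p|<|q-p|/2$. Choose successive points $z_0=z,z_1,\ldots,z_J=q$ of the curve with $|z_j-p|=2^j|z-p|$ for $j<J$ and $|q-p|\leq2^J|z-p|$. Let $u_j$ be the unit vector in the direction of $z_j-p$. Applying~\eqref{eq:weakstraight} to the subarc from $p$ to $z_{j+1}$ gives
\begin{equation*}
|u_j-u_{j+1}|\leq\frac{2\dist(z_j,[p,z_{j+1}])}{|z_j-p|}\leq Cn^{\eps/2}(2^j|z-p|)^{\xi-1}\,.
\end{equation*}
Summing over $j$ yields $\dist(z,[p,q])\leq|z-p|\,|u_0-u_J|\leq Cn^{\eps/2}|z-p|^\xi$.
\end{proof}

\section{The induction}\label{sec:induction}

For $\theta\in(\theta_a,1)$, let
\begin{equation}\label{eq:exponents}
\xi\coloneqq\frac{1+\theta}2\,,\qquad\gamma\coloneqq\max\Bigl\{\frac\xi2,\ \frac{1+(1-a)\xi}2,\ 1-\frac a2\Bigr\}\,,\qquad\delta\coloneqq\frac{\theta-\gamma}2\,.
\end{equation}
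Each term in $\gamma$ is less than $\theta$ exactly when $\theta$ exceeds the corresponding term in $\theta_a$. Hence $0<\delta<3/8$.

\begin{proposition}[Induction step]\label{prop:induction}
If $\theta\in(\theta_a,1)$ is admissible, then so is $\theta-2\delta^2$.
\end{proposition}

The passage from admissibility to an exponential moment uses an interpolation modeled on the one in~\cite{AB}.

\begin{proof}[Proof of Theorem~\ref{thm:general}, given Proposition~\ref{prop:induction}]
By Lemma~\ref{lem:base}, there are admissible exponents in $[\theta_a,1)$. Their infimum is admissible, and by Proposition~\ref{prop:induction} it equals $\theta_a$.

Fix $\theta\in(\theta_a,1)$ and $A\geq1$, and suppose that $|T_r-r|\leq\Os_{3/2}(Ar^\theta)$ for $1\leq r\leq n/2$. We prove this bound at $r=n$, for all $n$ above a threshold independent of $A$. The theorem follows, since below the threshold the bound holds once $A$ is large.

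Let $K$ be a large integer, to be fixed independently of $A$ and $n$, and let $\ell\coloneqq n/K$. For $1\leq i\leq K$, let
\begin{equation*}
X_i\coloneqq\sup\bigl\{|T(p,q)-|p-q||:|p|=i\ell,\ |p-q|\leq\Lambda\ell\bigr\}\,.
\end{equation*}
Crossing the shell $\{(i-1)\ell\leq|z|\leq i\ell\}$ costs at least $\ell-X_i$, and $T((i-1)\ell e_1,i\ell e_1)\leq\ell+X_i$. Hence $|T_n-n|\leq\sum_iX_i$.

Let $V_i$ and $U_i$ be the open neighborhoods of radii $3\Lambda^3\ell$ and $4\Lambda^3\ell$ of the sphere $\{|z|=i\ell\}$. In the definition of $X_i$ we may replace $T$ by $T^{V_i}$. Let $\overline X_i\coloneqq\E[X_i\mid\F(U_i)]$. Lemma~\ref{lem:gauss} with $h=0$ gives $|X_i-\overline X_i|\leq\Os_2(C(K)n^{1-a/2}\log n)$. As $\theta>1-a/2$, for large $n$ we have
\begin{equation}\label{eq:tailerror}
\sum_i|X_i-\overline X_i|\leq\Os_{3/2}(n^\theta/4)\,.
\end{equation}

Let $\zeta_i\coloneqq(\overline X_i/(C_1A\ell^\theta))^{3/2}$. For a suitable $C_1$, the induction hypothesis, a sum over pairs of integer points and Jensen's inequality give $\E[e^{\zeta_i}]\leq Cn^{2d}$. The $\zeta_i$ split into $m$ families of independent variables, and neither $m$ nor $C_1$ depends on $K$. By H\"older's inequality, $\E[\exp(m^{-1}\sum_i\zeta_i)]\leq n^{C(K)}$. Moreover,
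\begin{equation*}
\Bigl(\frac{4\sum_i\overline X_i}{An^\theta}\Bigr)^{3/2}\leq(4C_1K^{1/3-\theta})^{3/2}\sum_i\zeta_i\leq\frac1m\sum_i\zeta_i
\end{equation*}
once $K$ is large, because $\theta>1/3$. We fix such a $K$.

Let $Z\coloneqq|T_n-n|/(An^\theta)$. The last bounds, \eqref{eq:tailerror} and convexity give $\E[\exp((2Z)^{3/2})]\leq n^C$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\E[\exp(Z^{3/2})]\leq e^{1/8}+\bigl(n^C\,\Pp[|T_n-n|>n^\theta/4]\bigr)^{1/2}\,.
\end{equation*}
The right side does not depend on $A$, and it is at most $2$ for large $n$ since $\theta_a$ is admissible.
\end{proof}

\section{Two sources in a directed model}\label{sec:directed}

In this section we prove~(a) for a model with independent layers. Let $K\geq2$ be an integer, let $\kappa>0$, and let $\Delta_i(u,v)\coloneqq\kappa i\,\angle(u,v)$ for $u,v\in\Sp$. Let $t_2,\ldots,t_K$ be independent random continuous functions on $\Sp\times\Sp$ such that:
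\begin{enumerate}
\item[(i)] $|t_i-\Delta_i|\leq2$;
\item[(ii)] $t_i(g\,\cdot,g\,\cdot)$ has the law of $t_i$, for every rotation $g$;
\item[(iii)] the restrictions of $t_i$ to $P\times\Sp$ and $P'\times\Sp$ are independent if $\Delta_i(P,P')\geq50$.
\end{enumerate}
A \emph{chain} from $x$ is a sequence $u_K=x,u_{K-1},\ldots,u_1$ of points of $\Sp$. We let
\begin{equation}\label{eq:F}
F(x)\coloneqq\min\sum_{i=2}^Kt_i(u_i,u_{i-1})\,,
\end{equation}
the minimum being taken over the chains from $x$.

\begin{proposition}[Diffusive increments]\label{prop:directed}
For all $x,y\in\Sp$, and with an absolute constant $C$,
\begin{equation*}
|F(x)-F(y)|\leq\Os_2\bigl(C(1+\Delta_K(x,y))^{1/2}\bigr)\,.
\end{equation*}
\end{proposition}

\begin{proof}
Replacing $t_K$ by $\Delta_K$ changes $F$ by at most $2$, so we assume that $t_K=\Delta_K$. Then $F$ is $1$-Lipschitz for $\Delta_K$. Fix $x,y\in\Sp$, a delay $s\in\R$, and a rotation $g$ with $\Delta_K(gu,u)\leq1$ for all $u$. We construct a copy $(\widetilde t_i)_i$ of $(t_i)_i$ whose minimum $\widetilde F$ satisfies
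\begin{equation}\label{eq:coupling}
\min\{F(gx),F(y)+s\}\leq\min\{\widetilde F(x),\widetilde F(y)+s\}+C\mathbf 1_{\{|\widetilde F(x)-\widetilde F(y)-s|\leq C\}}\,.
\end{equation}
This suffices. Indeed, let $x\neq y$ and $k\coloneqq\lceil\Delta_K(x,y)\rceil$, and let $g$ be a rotation by the angle $\angle(x,y)/k$, in a plane containing $x$ and $y$, with $g^kx=y$. By~(ii) and the expectation of~\eqref{eq:coupling}, Lemma~\ref{lem:criterion} applies to $X_j\coloneqq F(g^{-j}y)$. It bounds $F(x)-F(y)$ from above, and we then exchange $x$ and $y$.

\emph{Step 1.} We construct the layers one at a time, starting from $\widetilde t_K\coloneqq\Delta_K$. Suppose that $\widetilde t_j$ has been defined for $j>i$. Let $R_i(u)$ be the minimum of $\sum_{j>i}\widetilde t_j(u_j,u_{j-1})$ subject to $u_K=x$ and $u_i=u$. Let $B_i(u)$ be $s$ plus the same minimum with $u_K=y$. We say that $u$ is \emph{blue} at level $i$ if $B_i(u)\leq R_i(u)$. Changing the last step and using~(i) gives
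\begin{equation}\label{eq:coarse}
R_i(u')\leq R_i(u)+2\Delta_i(u,u')+4\,.
\end{equation}

For $i\geq2$, fix a finite partition of $\Sp$ into cells of $\Delta_i$-diameter at most one. Let $P_i$ be the union of the cells that contain a blue point, and let $P_i'$ be the union of the cells at $\Delta_i$-distance at least $51$ from $P_i$. We set
\begin{equation*}
\widetilde t_i(u,v)\coloneqq t_i(u,v)\quad\text{for }u\in P_i\,,\qquad\widetilde t_i(u,v)\coloneqq t_i(gu,gv)\quad\text{for }u\in P_i'\,.
\end{equation*}
The pair $(P_i,P_i')$ takes finitely many values and is determined by the earlier layers, of which $t_i$ is independent. Both $P_i'$ and $gP_i'$ are at $\Delta_i$-distance at least $50$ from $P_i$. By~(ii) and~(iii), given the earlier layers, we have thus defined a function with the law of the restriction of $t_i$ to $(P_i\cup P_i')\times\Sp$. We extend it to $\Sp\times\Sp$ by sampling from the conditional law given this restriction, with independent randomness. Then $(\widetilde t_i)_i$ has the law of $(t_i)_i$.

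\emph{Step 2.} We prove~\eqref{eq:coupling}. Let $z$ be blue at level $i$. Every point of a sequence attaining $B_i(z)$, at a level below $K$, is blue at that level, since otherwise $R_i(z)<B_i(z)$. Hence
\begin{equation}\label{eq:blue}
\text{this sequence has the same cost, $B_i(z)-s$, for $(t_j)_j$ and for $(\widetilde t_j)_j$.}
\end{equation}
If $\widetilde F(y)+s\leq\widetilde F(x)$, then a minimizer of $B_1$ is blue, so $F(y)\leq\widetilde F(y)$ and~\eqref{eq:coupling} holds.

Suppose now that $\widetilde F(x)<\widetilde F(y)+s$, and let $(u_j)_j$ be a chain attaining $\widetilde F(x)$. If $u_j\in P_j'$ for all $2\leq j<K$, then the chain $(gu_j)_j$ shows that $F(gx)\leq\widetilde F(x)$, and~\eqref{eq:coupling} holds again.

Otherwise, let $i\geq2$ be the smallest index with $u_i\notin P_i'$. There is a blue point $z$ at level $i$ with $\Delta_i(z,u_i)\leq53$. By~\eqref{eq:coarse},
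\begin{equation*}
B_i(z)\leq R_i(z)\leq R_i(u_i)+C\,.
\end{equation*}
By~(i), both $\widetilde t_i(z,u_{i-1})$ and $t_i(z,gu_{i-1})$ are at most $\widetilde t_i(u_i,u_{i-1})+C$. By the choice of $i$, we have $t_j(gu_j,gu_{j-1})=\widetilde t_j(u_j,u_{j-1})$ for $2\leq j<i$. We continue the sequence in~\eqref{eq:blue} by $u_{i-1},\ldots,u_1$ in the new environment and by $gu_{i-1},\ldots,gu_1$ in the old one. This gives
\begin{equation*}
\widetilde F(y)+s\leq\widetilde F(x)+C\qquad\text{and}\qquad F(y)+s\leq\widetilde F(x)+C\,.
\end{equation*}
The first inequality shows that the indicator in~\eqref{eq:coupling} equals one, and the second then proves~\eqref{eq:coupling}.
\end{proof}

\section{Passage times across shells}\label{sec:shells}

We fix an admissible $\theta\in(\theta_a,1)$, the exponents~\eqref{eq:exponents}, and $0<\eps\leq(1-\xi)/20$. Throughout, $n$ is large. The aim of this section is the following estimate.

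\begin{proposition}[Increments on a sphere]\label{prop:increments}
If $|x|=|y|=n$ and $|x-y|\leq n^{\xi+3\eps}$, then
\begin{equation*}
|T(0,x)-T(0,y)|\leq n^{\theta-2\delta^2+7\eps}
\end{equation*}
with overwhelming probability, uniformly in $x$ and $y$.
\end{proposition}

We use the scales
\begin{equation*}
K\coloneqq\lceil n^\delta\rceil\,,\qquad\ell\coloneqq n/K\,,\qquad W\coloneqq n^{2\eps}\ell^\xi\,,\qquad M\coloneqq n^{5\eps}\ell^\theta\,,
\end{equation*}
which satisfy $\ell\geq n^{1/2}$, $W=o(\ell)$ and $W^2/\ell=o(M)$. For $u,v\in\Sp$, let
\begin{equation*}
\Delta_i(u,v)\coloneqq\frac{i\ell}W\angle(u,v)\,,\qquad f_i(u)\coloneqq T(0,i\ell u)-i\ell\,,\qquad\tau_i(u,v)\coloneqq T(i\ell u,(i-1)\ell v)-\ell\,.
\end{equation*}
Let $E$ be the event of Lemma~\ref{lem:straight}. The first lemma says that on $E$ the functions $f_i$ are approximately related by a minimization over short steps.

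\begin{lemma}\label{lem:dynamic}
On $E$, the following hold for $2\leq i\leq K$ and $u\in\Sp$. For every $v\in\Sp$,
\begin{equation}\label{eq:sub}
f_i(u)-f_{i-1}(v)\leq\min\bigl\{\tau_i(u,v),\ M(\Delta_i(u,v)+1)\bigr\}\,.
\end{equation}
For some $v$ with $\Delta_i(u,v)\leq1$,
\begin{equation}\label{eq:super}
-M\leq\tau_i(u,v)\leq f_i(u)-f_{i-1}(v)+1\,.
\end{equation}
\end{lemma}

\begin{proof}
If $\Delta_i(u,v)\leq2$, then $\ell^2\leq|i\ell u-(i-1)\ell v|^2\leq\ell^2+4W^2$. So~\eqref{eq:uniform} gives
\begin{equation}\label{eq:shortstep}
|\tau_i(u,v)|\leq M/8\qquad\text{if }\Delta_i(u,v)\leq2\,.
\end{equation}
Take a near-geodesic from $i\ell u$ to $0$, a point $z=(i-1)\ell v$ on it, and let $D\coloneqq\dist(z,[0,i\ell u])$. Then $|z-(i-1)\ell u|\leq2D$, so $D\leq n^\eps(1+\ell+2D)^\xi$ by~\eqref{eq:straight}. Since $\ell^{1-\xi}>4n^\eps$, this forces $D<\ell$ and then $D\leq4n^\eps\ell^\xi$. Hence $\Delta_i(u,v)\leq1$. With~\eqref{eq:shortstep} and the definition of a near-geodesic, this proves~\eqref{eq:super}.

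The first bound in~\eqref{eq:sub} is the triangle inequality. If $\Delta_i(u,u')\leq1$, we apply it to $u'$ and to the point $v$ just found. By~\eqref{eq:super} and~\eqref{eq:shortstep}, we get $f_i(u')\leq f_i(u)+M/2$. Iterating along a great circle gives $f_i(u)-f_i(v)\leq M(\Delta_i(u,v)+1)/2$ for all $u$ and $v$. Adding $f_i(v)-f_{i-1}(v)\leq\tau_i(v,v)\leq M/8$ gives the second bound in~\eqref{eq:sub}.
\end{proof}

The next lemma replaces the $\tau_i$ by functions with the independence required in Section~\ref{sec:directed}. The exponent $\gamma$ measures the cost of this replacement.

\begin{lemma}\label{lem:localize}
There are independent random continuous functions $\overline\tau_2,\ldots,\overline\tau_K$ on $\Sp\times\Sp$ with the properties \textup{(ii)} and~\textup{(iii)} of Section~\ref{sec:directed} such that, with overwhelming probability, for all $i,u,v$,
\begin{equation}\label{eq:localize}
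\overline\tau_i(u,v)\geq\tau_i(u,v)-n^{\gamma+3\eps}\,,\qquad\text{and}\qquad\overline\tau_i(u,v)\leq\tau_i(u,v)+n^{\gamma+3\eps}\ \text{ if }\Delta_i(u,v)\leq1\,.
\end{equation}
\end{lemma}

\begin{proof}
Let
\begin{equation*}
V_i(u)\coloneqq\bigl\{z:(i-1)\ell+1<|z|<i\ell-1,\ \Delta_i(u,z/|z|)<10\bigr\}\,,
\end{equation*}
and define $U_i(u)$ in the same way with $20$ in place of $10$. Moving a point of norm at least $(i-1)\ell$ by at most $W$ changes its direction by at most $2\pi$ in the distance $\Delta_i$. Let
\begin{equation*}
Y_i(u,v)\coloneqq T^{V_i(u)}(i\ell u,(i-1)\ell v)-\ell\qquad\text{and}\qquad\overline Y_i(u,v)\coloneqq\E[Y_i(u,v)\mid\F(U_i(u))]\,.
\end{equation*}

\emph{Step 1.} We compare $Y_i$ with $\tau_i$. Always $Y_i\geq\tau_i$. We claim that, on $E$,
\begin{equation}\label{eq:restrict}
Y_i(u,v)\leq\tau_i(u,v)+CW^{1/2}\qquad\text{if }\Delta_i(u,v)\leq2\,.
\end{equation}
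Let $p\coloneqq i\ell u$ and $q\coloneqq(i-1)\ell v$. Let $z$ lie on a near-geodesic from $p$ to $q$, and suppose that $r\coloneqq\min\{|z-p|,|z-q|\}$ is at least $W^{1/2}$. Since $n^{1/8}\leq r\leq C\ell$, the bound~\eqref{eq:straight} gives $\dist(z,[p,q])\leq\min\{r/10,W\}$. Since $W=o(\ell)$, the norm increases along the segment from $q$ to $p$ at a rate of at least $1/2$. Hence $z$ lies in the shell, at distance at least $r/3$ from its two spheres, and $\Delta_i(u,z/|z|)\leq2+2\pi$. So $z\in V_i(u)$. We obtain~\eqref{eq:restrict} by replacing the two ends of the curve by segments of length $W^{1/2}$.

\emph{Step 2.} We compare $Y_i$ with $\overline Y_i$. The points of $V_i(u)$ at distance less than $W$ from $U_i(u)^c$ lie within $CW$ of $i\ell u$ or of $(i-1)\ell u$. We apply Lemma~\ref{lem:gauss} with $r=C\ell$, $H=W$ and $h=CW$. Since $W+\ell W^{1-a}+\ell^{2-a}\leq3n^{2\gamma+2\eps}$, it gives
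\begin{equation}\label{eq:condexp}
|Y_i(u,v)-\overline Y_i(u,v)|\leq\Os_2(Cn^{\gamma+\eps}\log n)\,.
\end{equation}

\emph{Step 3.} We average to make this bound uniform. Take a jointly measurable version of $\overline Y_i$. Let $\widehat\tau_i(u,v)$ and $\overline\tau_i(u,v)$ be the averages of $Y_i(u',v')$ and $\overline Y_i(u',v')$ over $\angle(u,u')\leq1/n$ and $\angle(v,v')\leq1/n$. Both functions are $Cn^2$-Lipschitz, because $|Y_i|\leq Cn$, and their difference satisfies~\eqref{eq:condexp}. A union bound over a net gives $\max_i\sup|\widehat\tau_i-\overline\tau_i|\leq n^{\gamma+2\eps}$ with overwhelming probability. The same averaging changes $\tau_i$ by at most $2\Lambda$, and $W^{1/2}\leq n^{\gamma+\eps}$. So Step~1 gives~\eqref{eq:localize}.

The construction commutes with rotations, which gives~(ii). The function $\overline\tau_i(u,\cdot)$ is measurable with respect to $\F(U)$, where $U$ is defined like $U_i(u)$ with $21$ in place of $20$. Two such sets are at distance at least one if they lie in different shells, or if their axes are at $\Delta_i$-distance at least $50$. This gives the independence over $i$ and~(iii).
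\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:increments}]
Let $t_i(u,v)$ be the point of $[\Delta_i(u,v)-2,\Delta_i(u,v)+2]$ closest to $\overline\tau_i(u,v)/M$. These functions satisfy all the hypotheses of Section~\ref{sec:directed}, and we define $F$ by~\eqref{eq:F}.

Suppose that $E$ and~\eqref{eq:localize} hold. By~\eqref{eq:sub}, for all $u$ and $v$,
\begin{equation*}
Mt_i(u,v)\geq\min\{\overline\tau_i(u,v),M(\Delta_i(u,v)+2)\}\geq f_i(u)-f_{i-1}(v)-n^{\gamma+3\eps}\,.
\end{equation*}
For the point $v$ in~\eqref{eq:super},
\begin{equation*}
Mt_i(u,v)\leq\max\{\overline\tau_i(u,v),-M\}\leq f_i(u)-f_{i-1}(v)+n^{\gamma+3\eps}+1\,.
\end{equation*}
We sum these bounds along chains. Since $|f_1|\leq M$ by~\eqref{eq:uniform}, we get
\begin{equation*}
\sup_{\Sp}|MF-f_K|\leq2Kn^{\gamma+3\eps}+M\,.
\end{equation*}

For $x$ and $y$ as in the statement, $\Delta_K(x/n,y/n)\leq2n^\eps K^\xi$. By Proposition~\ref{prop:directed}, with overwhelming probability $|F(x/n)-F(y/n)|\leq n^\eps K^{\xi/2}$, and so
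\begin{equation*}
|T(0,x)-T(0,y)|\leq3n^{\theta+6\eps}K^{\xi/2-\theta}+4Kn^{\gamma+3\eps}\,.
\end{equation*}
This proves the proposition, because $\theta-\xi/2\geq2\delta$ and $\gamma+\delta=\theta-\delta\leq\theta-2\delta^2$.
\end{proof}

\section{The induction step and the lower bounds}\label{sec:completion}

We now convert the bound on increments into a bound on fluctuations, and then show that the resulting exponent is optimal for $a\leq3/2$.

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
Let $\eps>0$ be small, and let $H\coloneqq n^{\xi+2\eps}$. Let $V$ and $U$ be the open neighborhoods of $[0,ne_1]$ of radii $H$ and $2H$, and let $Y\coloneqq\E[T^V(0,ne_1)\mid\F(U)]$. By Lemma~\ref{lem:straight}, and by Lemma~\ref{lem:gauss} with $h=0$, we have $|T_n-Y|\leq n^{\gamma+2\eps}$ with overwhelming probability.

Define $Y'$ in the same way for the segment translated by $b\coloneqq5He_2$. Then $Y'$ is an independent copy of $Y$. By~\eqref{eq:three} and Proposition~\ref{prop:increments},
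\begin{equation*}
|Y-Y'|\leq5n^{\theta-2\delta^2+7\eps}
\end{equation*}
with overwhelming probability. A median $m_n$ of $Y$ satisfies $\Pp[|Y-m_n|>t]\leq2\Pp[|Y-Y'|>t]$. Hence $|T_n-m_n|\leq n^{\theta-2\delta^2+8\eps}$ with overwhelming probability. By Lemma~\ref{lem:center}, the exponent $\theta-2\delta^2+8\eps$ is admissible for all small $\eps$, and therefore so is $\theta-2\delta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Theorem~\ref{thm:general} and Lemma~\ref{lem:straight} give the upper bounds, with $\xi=(1+\theta_a)/2$. For $1<a\leq3/2$, we have $\xi=3/(3+a)$ and $1+(1-a)\xi=2\theta_a$.

Geodesics exist because $\rho$ is continuous. For $1\leq H\leq n$, let $p_H$ be the probability that some geodesic from $0$ to $ne_1$ stays within distance $H$ of $[0,ne_1]$. Let $U$ be the $2H$-neighborhood of this segment, and let $\phi(t)$ be the mean of $T_n$ for the noise $\omega+t\mathbf 1_U$. By the Cameron--Martin formula,
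\begin{equation*}
\phi'(0)=\operatorname{Cov}[T_n,\omega(U)]\leq C\bigl(nH^{d-1}\Var[T_n]\bigr)^{1/2}\,.
\end{equation*}

The function $\chi*\mathbf 1_U$ is nonnegative, and it is at least $cH^{(d-a)/2}$ within distance $H$ of the segment. Fix $\eps>0$. With overwhelming probability, $|\chi*\omega|\leq(\log n)^{2/3}$ on the ball of radius $2n$, and then $\psi'(\chi*\omega)\geq n^{-\eps}$ there. For $t<0$, the shifted noise gives a smaller density, and we bound its passage time by the new cost of a geodesic for $\omega$. Letting $t\uparrow0$ and using Fatou's lemma gives $\phi'(0)\geq c(p_H-1/n)_+\,n^{1-\eps}H^{(d-a)/2}$ for large $n$. Therefore
\begin{equation}\label{eq:lower}
\Var[T_n]\geq c(p_H-1/n)_+^2\,n^{1-2\eps}H^{1-a}\,.
\end{equation}

We take $H=n$ if $a\leq1$ and $H=n^{\xi+\eps}$ if $a>1$. In both cases $p_H\to1$, and~\eqref{eq:lower} gives $\Var[T_n]\geq cn^{2\theta_a-3\eps}$.

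Finally, let $a>1$ and $H=n^{\xi-\kappa}$ with $0<\kappa<\xi$. Comparing~\eqref{eq:lower} with $\Var[T_n]\leq Cn^{2\theta_a+2\eps}$ gives $(p_H-1/n)_+^2\leq Cn^{4\eps-(a-1)\kappa}$. For small $\eps$, this shows that $p_H\to0$.
\end{proof}

\section{Local densities}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}, so Assumption~\ref{ass:local} is in force. The noise is independent on disjoint sets, and this lets us run the coupling of Section~\ref{sec:directed} cube by cube.

\begin{proposition}[Diffusive increments for local densities]\label{prop:local}
If $|x|=|y|$, then
\begin{equation*}
|T(0,x)-T(0,y)|\leq\Os_2(C|x-y|^{1/2})\,.
\end{equation*}
\end{proposition}

\begin{proof}
The bound is trivial for $|x-y|\leq2$, so we let $n\coloneqq|x|=|y|\geq1$. Let $s\in\R$, and let $g$ be a rotation with $|gz-z|\leq|z|/n$ for all $z$. As in the proof of Proposition~\ref{prop:directed}, Lemma~\ref{lem:criterion} with $k=\lceil n\angle(x,y)\rceil$ reduces the claim to constructing a copy $\widetilde\omega$ of $\omega$, with passage times $\widetilde T$, such that
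\begin{equation}\label{eq:localcoupling}
\min\{T(gx,0),T(y,0)+s\}\leq\min\{R(0),B(0)\}+C\mathbf 1_{\{|R(0)-B(0)|\leq C\}}\,.
\end{equation}
Here $R\coloneqq\widetilde T(x,\cdot)$ and $B\coloneqq s+\widetilde T(y,\cdot)$.

\emph{Step 1.} We measure the distance to the blue cluster, for an arbitrary configuration $\widetilde\omega$. Let $m\coloneqq\min\{R,B\}$. For $t\in\R\cup\{\infty\}$, let
\begin{equation*}
\beta_t(w)\coloneqq\min\bigl\{B(z)+\Lambda|w-z|:z=y\text{ or }B(z)\leq\min\{R(z),t\}\bigr\}\,,
\end{equation*}
and put $\beta\coloneqq\beta_\infty$ and $v\coloneqq\beta-m$. Then $\beta\geq B$. The function $v$ is nonnegative and $2\Lambda$-Lipschitz, and it vanishes on $\{B\leq R\}$. We claim that
\begin{equation}\label{eq:known}
\beta(w)-t\leq\beta_t(w)-t\leq\Lambda^2(\beta(w)-t)\qquad\text{if }t\leq m(w)\,.
\end{equation}
The first inequality is clear. For the second, let $z$ attain $\beta(w)$. We may assume that $z\neq y$ and $B(z)>t$. Let $t'\coloneqq\max\{t,s\}$. Since $\widetilde T$ is a length metric comparable to the Euclidean one, there is a point $z'$ with $B(z')=t'$ and $\widetilde T(z',z)=B(z)-t'$. By the triangle inequality, $B(z')\leq R(z')$, so $z'$ is allowed in the definition of $\beta_t$. Now $|z-z'|\leq\Lambda(B(z)-t')$ gives~\eqref{eq:known}.

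\emph{Step 2.} We construct $\widetilde\omega$. Cut $\R^d$ into cubes $Q$ of diameter one, with centers $c_Q$. On the cubes that miss the ball $\{|z|\leq10\Lambda^4n\}$, we sample $\widetilde\omega$ independently of $\omega$. On the other cubes we have $|gz-z|\leq C_1\coloneqq10\Lambda^4+1$, and we fill these one at a time.

At each step, let $Z$ be the union of the closed balls of radius $3$ around the centers of the unfilled cubes. Let $t\coloneqq\min_Zm$, and let $Q$ be the first unfilled cube, in a fixed order, whose ball contains a minimizer. The density outside $Z$ depends only on the filled cubes. Hence so does $t$, and so do the sets $\{R<t\}$ and $\{B<t\}$, together with the values of $R$ and $B$ on them. By continuity, the same is true of $\{R\leq t\}$ and $\{B\leq t\}$. Thus $Q$ and the number $v_Q\coloneqq\beta_t(c_Q)-t$ are determined by the filled cubes. Since $t\leq m(c_Q)\leq t+3\Lambda$, the bound~\eqref{eq:known} gives
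\begin{equation}\label{eq:score}
v(c_Q)\leq v_Q\leq\Lambda^2(v(c_Q)+3\Lambda)\,,
\end{equation}
however the remaining cubes are filled.

Let $M_1\coloneqq9\Lambda^3$ and $M_2\coloneqq\Lambda^2(M_1+2\Lambda(C_1+1)+3\Lambda)$. We fill $Q$ as follows:
\begin{itemize}
\item if $v_Q\leq M_1$, we call $Q$ blue and let $\widetilde\omega\coloneqq\omega$ on $Q$;
\item if $v_Q>M_2$, we call $Q$ red and let $\widetilde\omega\coloneqq\omega\circ g$ on $Q$, which uses $\omega$ on $gQ$;
\item otherwise, we use independent noise on $Q$.
\end{itemize}

No part of $\omega$ is used twice. Indeed, suppose that $Q$ is blue and that $gQ'$ meets $Q$. Then $|c_Q-c_{Q'}|\leq C_1+1$. We apply~\eqref{eq:score} to both cubes, for any completion of the noise present when the later one is selected. This gives $v_{Q'}\leq M_2$, so $Q'$ is not red. At each step we therefore read the noise on a new set, chosen from a finite list on the basis of the earlier steps. Hence $\widetilde\omega$ has the law of $\omega$.

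\emph{Step 3.} We prove~\eqref{eq:localcoupling}. All curves below lie in the ball of radius $5\Lambda^4n$. Let $M_3\coloneqq M_2+6\Lambda$. By~\eqref{eq:score} and Assumption~\ref{ass:local}, in this ball
\begin{equation}\label{eq:copies}
\rho(\widetilde\omega,z)=\rho(\omega,z)\ \text{ if }\dist(z,\{B\leq R\})\leq1\,,\qquad\rho(\widetilde\omega,z)=\rho(\omega,gz)\ \text{ if }v(z)>M_3\,.
\end{equation}
We first check that
\begin{equation}\label{eq:bluevalid}
s+T(y,w)\leq\beta(w)\qquad\text{for }|w|\leq2\Lambda^2n\,.
\end{equation}
Let $z$ attain $\beta(w)$, so that $\widetilde T(y,z)\leq\Lambda|w-y|$. We must show that $T(y,z)\leq\widetilde T(y,z)$, and we may assume that $z\neq y$. A curve from $y$ to $z$ whose cost for $\widetilde\omega$ is within $\lambda$ of the infimum lies in $\{B\leq R+\lambda\}$. By compactness, for small $\lambda$ it lies within distance one of $\{B\leq R\}$. By~\eqref{eq:copies}, it then has the same cost for $\omega$, and~\eqref{eq:bluevalid} follows.

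If $B(0)\leq R(0)$, then $\beta(0)=B(0)$, and~\eqref{eq:bluevalid} gives~\eqref{eq:localcoupling}. Suppose that $R(0)<B(0)$. For $\lambda\in(0,1)$, let $\pi_\lambda$ be a curve from $x$ to $0$ of cost at most $R(0)+\lambda$ for $\widetilde\omega$. If $v>M_3$ along every $\pi_\lambda$, then the curves $g\pi_\lambda$ show that $T(gx,0)\leq R(0)$, and~\eqref{eq:localcoupling} holds.

Otherwise, some $\pi_\lambda$ has a last point $w$ with $v(w)\leq M_3$. There $B(w)\leq\beta(w)\leq R(w)+M_3$. The part of $\pi_\lambda$ after $w$ costs at most $R(0)+1-R(w)$ for $\widetilde\omega$, and by~\eqref{eq:copies} its image under $g$ has the same cost for $\omega$. Using~\eqref{eq:bluevalid} and the segment $[w,gw]$, we obtain
\begin{equation*}
B(0)\leq R(0)+M_3+1\qquad\text{and}\qquad s+T(y,0)\leq R(0)+M_3+1+\Lambda C_1\,.
\end{equation*}
Together these give~\eqref{eq:localcoupling}.
\end{proof}

Applied to two tangent spheres, Proposition~\ref{prop:local} shows that $T$ is almost additive along a line.

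\begin{lemma}[Additivity]\label{lem:additive}
Let $0<r\leq r'$, $p\coloneqq-re_1$ and $q\coloneqq r'e_1$. Then
\begin{equation*}
0\leq T(p,0)+T(0,q)-T(p,q)\leq\Os_{3/2}(Cr^{1/3})\,.
\end{equation*}
In particular, $0\leq\E[T_n]-n\leq Cn^{1/3}$ for $n\geq1$.
\end{lemma}

\begin{proof}
Let $D$ be the quantity to be bounded. Since $D\leq2\Lambda r$, it is enough to estimate $\Pp[D>tr^{1/3}]$ for $1\leq t\leq2\Lambda r^{2/3}$.

A curve from $p$ to $q$ visits a point $w$ with $|w-p|=r$ and then a point $w'$ with $|w'-q|=r'$. We have $w\cdot e_1=-|w|^2/(2r)$ and $w'\cdot e_1\geq0$, so $|w-w'|$ is at least $|w|^2/(2r)$. It is also at least $|w'|-|w|$. With $\varrho\coloneqq\max\{|w|,|w'|\}$, it follows that
\begin{equation*}
D\leq\sup_{w,w'}\Bigl\{\bigl(T(p,0)-T(p,w)\bigr)+\bigl(T(q,0)-T(q,w')\bigr)-c\min\{\varrho^2/r,\varrho\}\Bigr\}\,.
\end{equation*}
Let $j\geq0$. By Proposition~\ref{prop:local} and~\eqref{eq:chaining}, the supremum of the two differences over $\varrho\leq2^jr^{2/3}$ is at most $\Os_2(C2^{j/2}r^{1/3})$. If $2^j>t^{1/2}$ and $\varrho>2^{j-1}r^{2/3}$, then the subtracted term is at least $c2^jt^{1/2}r^{1/3}$. Hence
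\begin{equation*}
\Pp[D>tr^{1/3}]\leq\sum_{2^j\leq t^{1/2}}2e^{-ct^22^{-j}}+\sum_{2^j>t^{1/2}}2e^{-ct2^j}\leq Ce^{-ct^{3/2}}\,.
\end{equation*}
The bound on the mean follows from the case $r=r'$ and~\eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix $N\geq1$, and let $A\geq1$ be the least number such that
\begin{equation}\label{eq:bootstrap}
|T_r-r|\leq\Os_{3/2}(Ar^{1/3})\qquad\text{for }0<r\leq N\,.
\end{equation}
It is finite because $|T_r-r|\leq\Lambda r$. We show that $A\leq CA^{1/2}$, which bounds $A$ independently of $N$. By Lemma~\ref{lem:additive}, the bound~\eqref{eq:bootstrap} extends to $r\leq4\Lambda^2N$ with $CA$ in place of $A$.

Let $1\leq n\leq N$, let $t$ exceed a large constant, and put
\begin{equation*}
H\coloneqq\min\{At^{1/2}n^{2/3},3\Lambda^2n\}\,.
\end{equation*}
Let $V$ be the open $H$-neighborhood of $[0,ne_1]$.

\emph{Step 1.} We show that
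\begin{equation}\label{eq:exit}
\Pp[\text{some near-geodesic from $0$ to $ne_1$ leaves $V$}]\leq Ce^{-ct^{3/2}}\,.
\end{equation}
The event is empty if $H=3\Lambda^2n$, so let $H=At^{1/2}n^{2/3}$. Put $X(z)\coloneqq T(0,z)-|z|$ for $z\in\overline V$.

For $j\geq0$, we first move $z$ toward the origin until its norm is a multiple of $8^{-j}n$. By Lemma~\ref{lem:additive} and~\eqref{eq:bootstrap}, this changes $X$ by at most $\Os_{3/2}(CA2^{-j}n^{1/3})$. The sphere so reached meets $\overline V$ in a set of diameter at most $4H$. We next move to the nearest point of a $4^{-j}n^{2/3}$-net of this set. By Proposition~\ref{prop:local}, this changes $X$ by at most $\Os_2(C2^{-j}n^{1/3})$. There are at most $C8^j(4^jAt^{1/2})^d$ possible final points, so~\eqref{eq:chaining} gives
\begin{equation*}
\sup_{\overline V}|X|\leq CAn^{1/3}\log(2At)+\Os_{3/2}(CAn^{1/3})\,.
\end{equation*}
The same bound holds for $X'(z)\coloneqq T(ne_1,z)-|z-ne_1|$.

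A near-geodesic that leaves $V$ contains a point $z\in\partial V$. By~\eqref{eq:detour},
\begin{equation*}
cA^2tn^{1/3}\leq|z|+|z-ne_1|-n\leq1+X(ne_1)-X(z)-X'(z)\,.
\end{equation*}
For large $t$, this event has probability at most $Ce^{-c(At)^{3/2}}$, which proves~\eqref{eq:exit}.

\emph{Step 2.} We compare two parallel segments. Let $b\coloneqq(2H+3)e_2$. By locality, $T^V(0,ne_1)$ and $T^{V+b}(b,ne_1+b)$ are independent and have the same law. We cut $b$ into at most $C$ vectors of length at most $n$ and apply~\eqref{eq:three} to each. Proposition~\ref{prop:local} then gives
\begin{equation*}
|T_n-T(b,ne_1+b)|\leq\Os_2(CA^{1/2}t^{1/4}n^{1/3})\,.
\end{equation*}
Let $T_n^*$ be an independent copy of $T_n$. By~\eqref{eq:exit}, the laws of $(T_n,T_n^*)$ and $(T_n,T(b,ne_1+b))$ differ by at most $Ce^{-ct^{3/2}}$ in total variation. Therefore
\begin{equation*}
\Pp\bigl[|T_n-T_n^*|>A^{1/2}tn^{1/3}\bigr]\leq Ce^{-ct^{3/2}}\,.
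\end{equation*}
This holds for all large $t$, so Jensen's inequality gives $|T_n-\E[T_n]|\leq\Os_{3/2}(CA^{1/2}n^{1/3})$. With the bound on the mean in Lemma~\ref{lem:additive} and the trivial bound for $n\leq1$, we conclude that $A\leq CA^{1/2}$.

Thus $A\leq C$ for every $N$, which is~\eqref{eq:main} with $\eps=0$. The bound on near-geodesics now follows from~\eqref{eq:exit} with $h=At^{1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKV} J.~Aaronson, D.~Gilat, M.~Keane and V.~de~Valk, \emph{An algebraic construction of a class of one-dependent processes}, Ann. Probab. 17 (1989).

\bibitem{AB} S.~Armstrong and A.~Bou-Rabee, \emph{Fluctuation bounds for rotationally invariant first-passage percolation}, arXiv:2610.42124.

\bibitem{ACS} S.~Armstrong, P.~Cardaliaguet and P.~Souganidis, \emph{Error estimates and convergence rates for the stochastic homogenization of Hamilton--Jacobi equations}, J. Amer. Math. Soc. 27 (2014).

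\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Springer, 2019.

\bibitem{BSS23} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Rotationally invariant first passage percolation: concentration and scaling relations}, arXiv:2312.14143.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier}, arXiv:2604.01214.

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm, \emph{First passage percolation has sublinear distance variance}, Ann. Probab. 31 (2003).

\bibitem{vdBK} J.~van~den~Berg and D.~Kiss, \emph{Sublinearity of the travel-time variance for dependent first-passage percolation}, Ann. Probab. 40 (2012).

\bibitem{Bogachev} V.~I.~Bogachev, \emph{Gaussian measures}, American Mathematical Society, 1998.

\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled, \emph{Minimal surfaces in strongly correlated random environments}, arXiv:2504.10379.

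\bibitem{Dewan} V.~Dewan, \emph{Variance bounds for Gaussian first passage percolation}, arXiv:2108.13916.

\bibitem{Drafts} FPP-fluctuations repository, \emph{Two sources and the fluctuation scale in planar first-passage percolation} and \emph{A matching fluctuation lower bound for a planar scalar metric}, unrefereed drafts, December 2026, as described in~\cite{Spece}.

\bibitem{GQ} Y.~Gu and J.~Quastel, \emph{Integration by parts and invariant measure for KPZ}, preprint, 2024.

\bibitem{HN} C.~D.~Howard and C.~M.~Newman, \emph{Geodesics and spanning trees for Euclidean first-passage percolation}, Ann. Probab. 29 (2001).

\bibitem{HHF} D.~A.~Huse, C.~L.~Henley and D.~S.~Fisher, \emph{Huse, Henley, and Fisher respond}, Phys. Rev. Lett. 55 (1985).

\bibitem{Kesten} H.~Kesten, \emph{On the speed of convergence in first-passage percolation}, Ann. Appl. Probab. 3 (1993).

\bibitem{Lacoin} H.~Lacoin, \emph{Influence of spatial correlation for directed polymers}, Ann. Probab. 39 (2011).

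\bibitem{MHKZ} E.~Medina, T.~Hwa, M.~Kardar and Y.-C.~Zhang, \emph{Burgers equation with correlated noise: renormalization-group analysis and applications to directed polymers and interface growth}, Phys. Rev. A 39 (1989).

\bibitem{Newman} C.~M.~Newman, \emph{A surface view of first-passage percolation}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995.

\bibitem{Qian} R.~Qian, \emph{Local jumps of Busemann functions in uniform last-passage percolation}, arXiv:2612.38671.

\bibitem{Spece} M.~Spece, \emph{A strict inequality for the time constant of planar random metrics, with an application to proposed variance bounds of order $n^{2/3}$}, arXiv:2612.45403.

\bibitem{Talagrand} M.~Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. 81 (1995).

\bibitem{WA} J.~Wehr and M.~Aizenman, \emph{Fluctuations of extensive functions of quenched random couplings}, J. Statist. Phys. 60 (1990).

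\end{thebibliography}
\end{document}
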